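\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Uc}{\mathcal U}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Bounded height in pencils of subgroups of semiabelian varieties,
and the height of Weierstrass points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated, constant-free group of rational maps
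from a curve $C$ to a semiabelian variety $G$ over $\Qb$, and let $Z$ be a
family of subvarieties of $G$ parametrised by $C$. We prove that the points
of $C$ at which some element of $\Gamma$ meets $Z$, without lying in $Z$,
have bounded height. Amoroso, Masser and Zannier \cite{AMZ} proved this for
tori and asked for abelian analogues; the theorem settles their question
for all constant groups. We also show that the higher order Weierstrass
points of a curve of genus at least two form a set of bounded height.
\end{abstract}

\section{Introduction}
Suppose that $\Gamma$ is a finitely generated group of sections of a family
of commutative algebraic groups over a curve $C$, all defined over $\Qb$.
We are concerned with the points $P$ of $C$ at which some $\gamma\in\Gamma$
satisfies a given algebraic equation that it does not satisfy identically.
The problem goes back to the specialisation theorems of Manin--Demjanenko
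(see \cite[5.2]{Serre}) and Silverman \cite{Sil1} for abelian varieties,
and of Bombieri--Masser--Zannier \cite{BMZ} for tori. There the equation is
$\gamma(P)=0$, and under suitable assumptions on the constant sections the
solutions have height bounded independently of $\gamma$.

For an equation that is unrelated to the group law these theorems give no
information. Beukers \cite{Beu} treated $t^n+(1-t)^n=1$ by explicit Pad\'e
approximation, and Amoroso--Masser--Zannier \cite[Th.~1.2]{AMZ} obtained
bounded height for an arbitrary family of subvarieties of a torus. In
\cite[2.3]{AMZ} they ask for the corresponding statements for abelian
varieties, and point out that even the case of a constant product of two
elliptic curves is open. Habegger's bounded height theorem \cite{Hab} is
not applicable, since the varieties that occur are degenerate
(cf.\ \cite[2.2]{AMZ}).

The abelian results known to us concern the points $P$ of a curve for which
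some multiple $nP$ lies on a second, fixed curve. If the two curves
coincide one can use R\'emond's form of Vojta's inequality \cite{Rem}, as
is noted in \cite{AMZ}. That inequality was extended to products of
different varieties by Dill \cite{Dill}, and Barroero--Dill--K\"uhne
\cite{BDK} have recently used a strengthening of the Vojta--R\'emond
inequality to answer the abelian version of Levin's question on two curves.

Our main result, Theorem~\ref{main}, is the full statement of
\cite[Th.~1.2]{AMZ} with the torus replaced by any semiabelian variety $G$
over $\Qb$. Thus $\Gamma$ may have any rank, the subvariety may have any
dimension and may move with $P$, and $G$ need not be split. Two limitations
should be mentioned. We do not treat non-isotrivial abelian schemes, about
which \cite{AMZ} also asks, and our constants, unlike those of \cite{AMZ},
come from a compactness argument and are not explicit.

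The case of a hypersurface has a classical application. On a curve of genus
one the Weierstrass points of the powers of an ample line bundle are, up to
translation, the torsion points, so they have bounded height. In higher
genus the height of Weierstrass points was estimated on average by
Silverman \cite{Sil2}, for hyperelliptic curves, and by Burnol \cite{Bur}.
We get a bound for each point (Corollary~\ref{weier-cor}). In particular,
only finitely many higher order Weierstrass points have bounded degree.

The paper is arranged as follows. Section~2 compares the height of
$\gamma(P)$ with the degree $d$ of $\gamma$. In Section~3 we estimate the
Taylor expansion of $\gamma-\gamma(P)$ at $P$. The outcome is that a
hypersurface of small height through the point $\gamma(P)$ can be moved so
that it contains the whole germ of $\gamma$, while its Taylor coefficients
of order $o(d)$ remain of small height (Proposition~\ref{osculate}).
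Section~4 deals with the relations of $\gamma$, that is, the families of
quadrics that contain it. Proposition~\ref{small-height} gives a full set
of relations of small height and of nearly minimal total degree, and
Proposition~\ref{small-degree} shows that the relations of degree $o(d)$
are accounted for by an algebraic subgroup. In Section~5 we exchange one
relation for the moving hypersurface and recover $\gamma(P)$ as a vector of
minors; its height then comes out too small. Section~6 contains the
applications.

The general plan, to construct relations by Siegel's lemma and compare them
with the given equation, is Thue's method as used in \cite{AMZ}. We replace
the Wronskian zero estimate and the descent of that paper by a dimension
count and a theorem of Kolchin \cite{Kol}. Estimating derivatives through
the addition law is a familiar device in transcendence theory.

\medskip
{\it Notation and conventions}: Varieties and points are defined over $\Qb$
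unless another field is named. $C$ is a smooth irreducible projective curve
of genus $g$ with function field $F$, and $\deg f$ is the number of poles
of $f\in F$, counted with multiplicity. The height $h$ of a vector is the
absolute logarithmic projective Weil height, with $h(0)=0$, and the height
of a polynomial is that of its coefficients. We fix a line bundle $\Hc$ on
$C$ of degree $e\ge 2g+1$ and a basis $t=(t_0,\dots,t_m)$ of its sections.
Then $H^0(\Hc^k)$ is spanned by monomials in $t$. Put $h(P)=h(t(P))/e$. If
$h_{\Lc}$ is a Weil height for a line bundle $\Lc$ on $C$, then
\cite[B.3]{HS}
\begin{equation}\label{quasi}
 h_{\Lc}(P)/h(P)\to\deg\Lc\qquad\text{as } h(P)\to\infty .
\end{equation}
The letter $c$ denotes positive constants, not always the same, that depend
on the fixed data but not on the variable section $\gamma$ or point $P$.

\section{Sections of a semiabelian variety}
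\subsection{Generalities}
For this subsection and the heights below see \cite{Kuh}. Let $G$ be a
semiabelian variety with toric part $T=\Gm^s$ and abelian quotient
$\pi:G\to A$, and let $x_1,\dots,x_s$ be the coordinates of $T$. Let
$\pi:\bar G\to A$ be the associated bundle with fibre $(\Pb^1)^s$. It is a
smooth projective variety on which $G$ acts, and the reduced divisor
$E=\bar G\setminus G$ is invariant and relatively ample. We can therefore
fix a very ample and projectively normal line bundle
\[
 L=\Oc(\nu E)\otimes\pi^*L_A ,
\]
where $\nu\ge1$ and $L_A$ is symmetric and very ample. Every positive power
of $L$ has the same properties. Let $\theta$ be a basis of $H^0(\bar G,L)$,
and write $\theta(y)$ for a coordinate vector of a point $y$. We also fix a
basis $\eta=(\eta_0,\dots,\eta_r)$ of
\[
 V=H^0(\bar G,L^2)
\]
that consists of quadratic monomials in $\theta$, and use it to identify
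$V$ with $\Qb^{\,r+1}$.

The next lemma is well known (cf.\ \cite{LR}).

\begin{lemma}\label{addition}
There are finitely many non-zero sections $\alpha_j$ of $L_A$ without
common zeros, and vectors $S_j$ of polynomials of bidegree $(2,2)$, with
the following property. If $y,z$ are points of $G$ over any extension field
of $\Qb$, then $S_j(\theta(y),\theta(z))$ is a multiple of $\theta(y+z)$,
and it is non-zero if and only if $\alpha_j(\pi(y-z))\ne0$.
\end{lemma}
\begin{proof}
Let $\{\alpha_j\}$ be a basis of $H^0(A,L_A)$. Addition extends to a
morphism from $U=(G\times\bar G)\cup(\bar G\times G)$ to $\bar G$, which
pulls $E$ back to the restriction of $E\times\bar G+\bar G\times E$. By the
theorem of the cube, $\theta_i(y+z)\,\alpha_j(\pi y-\pi z)$ is therefore a
section on $U$ of the exterior tensor square of
$\Oc(\nu E)\otimes\pi^*L_A^2$. Multiply it by the canonical section of
$\Oc(\nu E)\boxtimes\Oc(\nu E)$, which has no zeros on $G\times G$. The
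resulting section of $L^2\boxtimes L^2$ extends to $\bar G\times\bar G$,
because the complement of $U$ has codimension at least $2$. By projective
normality it is a polynomial of bidegree $(2,2)$.
\end{proof}

\subsection{Degrees and heights}
We call an element $\gamma$ of $G(F)$ a \emph{section}. It extends to a
morphism $C\to\bar G$, and its degree is $d(\gamma)=\deg\gamma^*L$. Let
$\Gamma\subset G(F)$ be a finitely generated subgroup, and let
$C^\circ\subset C$ be the dense open set on which all its elements take
values in $G$.

\begin{defn}
$\Gamma$ is \emph{constant-free} if, for every connected algebraic subgroup
$B$ of $G$, the image of $\Gamma$ in $(G/B)(F)$ contains no constant of
infinite order. It is \emph{admissible} if this holds for $B=0$ and $B=T$.
\end{defn}

For a torus, constant-free has the same meaning as in \cite{AMZ}.

Choose a free subgroup $\Gamma_1$ of finite index in $\Gamma\cap T(F)$, and
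a free subgroup $\Gamma_2\subset\Gamma$ that maps isomorphically onto
$\pi\Gamma$ modulo torsion. Let $\Gamma_0$ be a finite set of
representatives of $\Gamma/(\Gamma_1\oplus\Gamma_2)$. Denote by $|\cdot|$
the maximum norms with respect to fixed bases of $\Gamma_1$ and $\Gamma_2$.
If $\gamma=\gamma_0+\gamma_1+\gamma_2$ with $\gamma_i\in\Gamma_i$, put
\[
 \langle\gamma\rangle=1+|\gamma_1|+|\gamma_2|^2 .
\]

\begin{prop}\label{degrees}
Let $\Gamma$ be admissible and $\gamma\in\Gamma$.
\begin{enumerate}
\item $c^{-1}\langle\gamma\rangle\le 1+d(\gamma)\le c\langle\gamma\rangle$.
In particular, only finitely many elements of $\Gamma$ have bounded degree.
\item For a fixed point $P_0\in C^\circ$ we have
$h(\theta(\gamma(P_0)))\le c(1+d(\gamma))$.
\item For each $\varepsilon>0$ there is $h_0$, independent of $\gamma$,
such that
\[
 |h(\theta(\gamma(P)))-d(\gamma)h(P)|\le\varepsilon(1+d(\gamma))h(P)
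\]
when $P\in C^\circ$ and $h(P)\ge h_0$.
\end{enumerate}
\end{prop}
\begin{proof}
On $G(\Qb)$ we have $h\circ\theta=\hat h'+\hat h''\circ\pi+O(1)$. Here
$\hat h''$ is the N\'eron--Tate height of $L_A$, a non-negative quadratic
form, and $\hat h'$ is the canonical height of $\Oc(\nu E)$, which is a
seminorm: $\hat h'(ny)=|n|\hat h'(y)$ and
$\hat h'(y+z)\le\hat h'(y)+\hat h'(z)$ \cite[\S3]{Kuh}. By \eqref{quasi},
\begin{equation}\label{limits}
 \frac{\hat h'(\gamma(P))}{h(P)}\to d'(\gamma):=\nu\deg\gamma^*E,\qquad
 \frac{\hat h''(\pi\gamma(P))}{h(P)}\to d''(\gamma):=\deg(\pi\gamma)^*L_A
\end{equation}
for each $\gamma$, as $h(P)\to\infty$. So $d=d'+d''$, where $d'$ is a
seminorm on $\Gamma$ and $d''$ is a non-negative quadratic form on
$\pi\Gamma$ with integer values.

(1): The form $d''$ vanishes only on constants, and these are torsion.
Being rational, it is positive definite on $\pi\Gamma\otimes\mathbf R$.
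Hence $1+d''(\gamma)$ is comparable to $1+|\gamma_2|^2$. On $\Gamma_1$ we
have $d'(\gamma_1)=\nu\sum_{j}\sum_{P\in C}|\ord_Px_j(\gamma_1)|$. This is
comparable to $|\gamma_1|$, since $\Gamma_1$ contains no non-trivial
constant. Now use $|d'(\gamma)-d'(\gamma_1)|\le c(1+|\gamma_2|)$.

(2): A fixed seminorm on $\Gamma$ and a fixed quadratic form on $\pi\Gamma$
are bounded by $c\langle\gamma\rangle$.

(3): Seminorms, or quadratic forms, that converge at the points of a
lattice converge uniformly on bounded subsets of its real span. By
homogeneity, both errors in \eqref{limits} are thus at most
$\varepsilon\langle\gamma\rangle$ for all $\gamma$ once $h(P)$ is large.
Apply (1).
\end{proof}

\section{Taylor expansions}
\subsection{The size of a power series}
Let $k$ be a number field. At a place $v$ let $|\cdot|_v$ extend the usual
absolute value of $\mathbf Q_v$, and put
$n_v=[k_v:\mathbf Q_v]/[k:\mathbf Q]$. A \emph{system of radii} is a family
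of numbers $\rho_v\in(0,1]$, all but finitely many equal to $1$. Its
\emph{length} is $\ell=-\sum_vn_v\log\rho_v$. For
$f=\sum a_ju^j\in k[[u]]$ put
\[
 \|f\|_v=\sup_j|a_j|_v\rho_v^j\quad(v\text{ finite}),\qquad
 \|f\|_v=\sum_j|a_j|_v\rho_v^j\quad(v\text{ infinite}).
\]
The norm of a vector $y$ of power series is the largest norm of a
component. We only consider vectors for which $\|y\|_v$ is finite for all
$v$ and equal to $1$ for all but finitely many $v$. The \emph{size} of $y$
is then
\[
 \sigma(y)=\sum_vn_v\log\|y\|_v .
\]
Neither $\ell$ nor $\sigma$ changes if $k$ is enlarged, and the size of a
constant vector is its height. Decreasing the radii does not increase any
size.

\begin{lemma}\label{size}
\begin{enumerate}
\item Let $\Phi$ be a vector of polynomials with at most $M$ terms each,
homogeneous of degree $k_i$ in the $i$th group of variables. If
$y=\Phi(y_1,y_2,\dots)$ is non-zero, then
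$\sigma(y)\le h(\Phi)+\sum_i k_i\sigma(y_i)+\log M$.
\item A non-zero vector formed from coefficients of $y$ of order at most
$j$ has height at most $\sigma(y)+j\ell$.
\item If $y(0)\ne0$, one can decrease the radii so that $\ell$ increases by
at most $\sigma(y)$ and the new size of $y$ is at most $h(y(0))+\log2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The norms are submultiplicative and subadditive, and ultrametric at the
finite places. This gives (1). A coefficient $a$ of order at most $j$
satisfies $|a|_v\le\|y\|_v\rho_v^{-j}$, which gives (2). For (3), multiply
$\rho_v$ by $\lambda_v=|y(0)|_v/\|y\|_v\le1$. The length increases by
$\sigma(y)-h(y(0))$, and the new norm of $y-y(0)$ is at most
$\lambda_v\|y\|_v=|y(0)|_v$.
\end{proof}

An \emph{arc} is a point with values in $\Qb[[u]]$. We say that an arc in a
projective space has size at most $a$ if it has a coordinate vector $y$
with $y(0)\ne0$ and $\sigma(y)\le a$. Arcs in $G$ are measured in the
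embedding $\theta$. Given two arcs in $G$, choose $\alpha_j$ non-zero at
the image in $A$ of the difference of their origins.
Lemmas~\ref{addition} and~\ref{size} then show:
\begin{equation}\label{sum}
 \text{the sum of arcs of size at most $a$ and $b$ has size at most }
 2a+2b+c .
\end{equation}

\subsection{Expanding the sections}
Put $\zeta=t_1/t_0$. For all but finitely many $P\in C$ we have
$t_0(P)\neq0$ and $u=\zeta-\zeta(P)$ is a local parameter at $P$. Let $P_u$
be the corresponding arc in $C$, so that $f(P_u)$ is the Taylor series of a
function $f$ at $P$. We normalise $t(P_u)$ by $t_0=1$. We need a version of
Eisenstein's theorem that is uniform in $P$.

\begin{lemma}\label{eisenstein}
For each $P$ outside a finite set there is a system of radii such that
\begin{equation}\label{radii}
 \ell\le c(1+h(P)),\qquad \sigma(t(P_u))\le e\,h(P)+\log2 .
\end{equation}
\end{lemma}
\begin{proof}
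Let $f$ be one of the functions $t_i/t_0$ and let $\Phi(\zeta,f)=0$ be its
minimal equation. Discard the finitely many $P$ at which
$\partial\Phi/\partial f$ vanishes. Then $w=f(P_u)-f(P)$ satisfies an
equation
\[
 w=\sum_{2a+b\ge2}\beta_{ab}\,u^aw^b ,
\]
where the $\beta_{ab}$ are the values at $P$ of finitely many fixed
elements of $F$. Let $\beta_v$ be the maximum of $1$ and all
$|\beta_{ab}|_v$, for all $i$. If $v$ is infinite, multiply it by a
positive integer that bounds the number of terms in these equations. Put
$\rho_v=\beta_v^{-2}$; then $\ell\le c(1+h(P))$. The right hand side maps
series of norm at most $\beta_v^{-1}$ to series of norm at most
$\beta_v^{-1}$, and its iterates, starting at $0$, converge $u$-adically to
$w$. Hence $\|w\|_v\le1$ for all $v$, which gives the second inequality.
\end{proof}

The height of $\gamma(P)$ is about $d(\gamma)h(P)$. After subtracting
$\gamma(P)$ we get a bound in which $d(\gamma)$ is no longer multiplied by
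$h(P)$.

\begin{prop}\label{delta}
Let $\Gamma$ be admissible. There is a finite set
$\Sigma\supset C\setminus C^\circ$ such that each $P\in C\setminus\Sigma$
has a system of radii, satisfying \eqref{radii}, for which the arcs
\[
 \delta_\gamma=\gamma(P_u)-\gamma(P),\qquad\gamma\in\Gamma,
\]
have size at most $c(1+d(\gamma))$.
\end{prop}
\begin{proof}
Consider the following finitely many morphisms $\psi$ from
$C^\circ\times C^\circ$ to projective spaces. For $\gamma\in\Gamma_0$, and
for $\gamma\in\Gamma_2$ with $|\gamma|\le1$, take
$\psi(P',P)=\theta(\gamma(P')-\gamma(P))$. For $\gamma$ in the basis of
$\Gamma_1$ and $1\le j\le s$, take
$\psi(P',P)=(1:x_j(\gamma(P')-\gamma(P)))$. Each $\psi$ is constant on the
diagonal.

Represent $\psi$, near one point of the diagonal, by a vector $\Psi$ of
bihomogeneous polynomials that does not vanish there. For all but finitely
many $P$, the vector $y=\Psi(t(P_u),t(P))$ represents $\psi(P_u,P)$ and
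$y(0)\ne0$. With the radii of Lemma~\ref{eisenstein} we have
$\sigma(y)\le c(1+h(P))$, whereas $h(y(0))$ does not depend on $P$. Apply
Lemma~\ref{size}(3) to each $\psi$ in turn. Then \eqref{radii} still holds,
and all the arcs $\psi(P_u,P)$ have size at most $c$.

The map $\gamma\mapsto\delta_\gamma$ is a homomorphism. An element of
$\Gamma_2$ of norm at most $2^{k+1}$ is a sum of two elements of norm at
most $2^k$. So, by \eqref{sum} and induction, $\delta_{\gamma_2}$ has size
at most $c\,4^k$ when $|\gamma_2|\le2^k$. Its size is therefore at most
$c(1+|\gamma_2|^2)$.

If $\gamma_1\in\Gamma_1$, then $x_j(\delta_{\gamma_1})$ is a product of at
most $c|\gamma_1|$ of the above arcs in $\Gm\subset\Pb^1$ and their
inverses. Inversion interchanges the two coordinates and multiplication is
coordinatewise, so the product has size at most $c|\gamma_1|$. On
$(\Pb^1)^s$ the embedding $\theta$ is given by fixed multihomogeneous
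polynomials without common zeros. Hence $\delta_{\gamma_1}$ has size at
most $c(1+|\gamma_1|)$.

Two more applications of \eqref{sum} bound the size of $\delta_\gamma$ by
$c\langle\gamma\rangle$, and Proposition~\ref{degrees}(1) finishes the
proof.
\end{proof}

From now on sizes at $P$ refer to these radii.

\begin{prop}\label{osculate}
Let $\Gamma$ be admissible, $\gamma\in\Gamma$ and $P\notin\Sigma$. Let $f$
be a non-zero linear form in $\theta$ that vanishes at $x=\gamma(P)$. Then
there is a series $Q=\sum_jQ_ju^j$ with coefficients in $V$ such that
\begin{enumerate}
\item $Q$ vanishes on the arc $\gamma(P_u)$;
\item $Q_0$ and $f$ have the same zeros in a Zariski neighbourhood of $x$;
\item $\sigma(Q)\le h(f)+c(1+d(\gamma))$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $z$ be the coordinate vector of $\delta_{-\gamma}=-\delta_\gamma$ given
by Proposition~\ref{delta}, and note that $d(-\gamma)=d(\gamma)$. Choose
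$j$ with $\alpha_j(\pi x)\ne0$ and put $Q=f(S_j(\theta,z))$. Since
$\gamma(P_u)-\delta_\gamma=x$, Lemma~\ref{addition} gives (1). Since $z(0)$
represents the origin of $G$, the same lemma shows that $Q_0$ and $f$ have
the same zeros in $G$ wherever $\alpha_j\circ\pi\ne0$. The components of
$Q$ are fixed polynomials, linear in the coefficients of $f$ and quadratic
in $z$, so Lemma~\ref{size}(1) gives (3).
\end{proof}

\section{The relations of a section}
\subsection{Relations of small height}
For a section $\gamma$ of degree $d$ consider the exact sequence
\[
 0\to\Mc\to V\otimes\Oc_C\to\gamma^*L^2\to0 .
\]
The vector bundle $\Mc$ has rank $r$ and degree $-2d$. A \emph{relation of
degree $k$} for $\gamma$ is a global section of $\Mc\otimes\Hc^k$. In other
words it is an element $R=\sum_ia_i\eta_i$ of $H^0(\Hc^k)\otimes V$ such
that $\sum_ia_i\gamma^*\eta_i=0$. For each $k$ we choose a basis of
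$H^0(\Hc^k)$ that consists of monomials in $t$, and let $h(R)$ be the
height of the coefficients of $R$ in this basis.

We use Siegel's lemma in the form of Bombieri and Vaaler
\cite[2.9]{BG}.

\begin{lemma}\label{siegel}
Let a matrix with $n$ columns have entries in a fixed number field, and
suppose that the vector of all its entries has height at most $b$. Then its
kernel has a basis whose heights have sum at most $n(b+\log n+c)$.
\end{lemma}

\begin{prop}\label{small-height}
Let $\Gamma$ be admissible, $\gamma\in\Gamma$, $d=d(\gamma)$, and let
$\tau$ be an integer with $1\le\tau\le d$. Then $\gamma$ has relations
$R_1,\dots,R_r$, linearly independent over $F$, whose degrees $k_i$ and
heights satisfy
\[
 e(k_1+\dots+k_r)\le2d+c\tau,\qquad h(R_i)\le c\,d^2/\tau ,
\]
with $c$ independent of $\tau$.
\end{prop}
\begin{proof}
a) We first disregard heights. Let $\mu_1\ge\dots\ge\mu_r$ be the
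Harder--Narasimhan slopes of $\Mc$, counted with multiplicity. Their sum is
$-2d$, and $\mu_1\le0$ because $\Mc$ lies in a trivial bundle. Put
$l_i=\lceil(2g-\mu_i)/e\rceil$. A vector bundle on $C$ whose slopes are all
at least $2g$ is globally generated. Hence $\Mc\otimes\Hc^{l_i}$ has a
globally generated subbundle of rank at least $i$, and we can choose
successively relations $R_i'$ of degree $l_i$ that are independent over
$F$. Put $k_i=l_i+\tau$. The first inequality holds, and in particular
$k_i\le cd$.

b) Let $k$ be one of the $k_i$. Fix $P_0\notin\Sigma$, and a number field
over which $C$, $G$, $\Gamma$, $P_0$ and the bases and polynomials fixed
above are defined. By Propositions~\ref{delta} and~\ref{degrees}(2) and
\eqref{sum}, the arc $\gamma(P_{0,u})=\delta_\gamma+\gamma(P_0)$ has a
coordinate vector $y$ over this field with $y(0)\neq0$ and
$\sigma(y)\le cd$. At $P_0$ we also have $\ell\le c$ and
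$\sigma(t(P_{0,u}))\le c$.

A section of $\Hc^k\otimes\gamma^*L^2$ is zero if its Taylor polynomial of
order $ek+2d$ at $P_0$ is zero. The relations of degree $k$ thus form the
kernel of a matrix with at most $cd$ columns, whose entries are
coefficients of order at most $ek+2d$ of the series
$t(P_{0,u})^{\beta}\eta_i(y)$, where $t^\beta$ runs through the basis of
$H^0(\Hc^k)$. By Lemma~\ref{size}(1) and (2) the vector of entries has
height at most $cd$. Lemma~\ref{siegel} gives a basis of the relations of
degree $k$ whose heights have sum at most $c_1d^2$, for a constant $c_1$.

c) Call an element of this basis small if its height is at most
$c_1d^2/\tau$. Fewer than $\tau$ elements are not small. On the other hand
$H^0(\Hc^\tau)R_i'$ is a space of relations of degree $k_i$, of dimension
at least $\tau+1$. So there is a non-zero $a_i\in H^0(\Hc^\tau)$ such that
$a_iR_i'$ is a linear combination of small basis elements. Expanding the
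non-zero product $a_1R_1'\wedge\dots\wedge a_rR_r'$, we find small basis
elements $R_i$ of degree $k_i$ with $R_1\wedge\dots\wedge R_r\ne0$.
\end{proof}

\subsection{Relations of small degree}
Fix a non-principal ultrafilter $\Uc$ on the positive integers. Below,
``almost all $n$'' means all $n$ in a set belonging to $\Uc$. Limits, and
the symbol $o(\cdot)$, are taken along $\Uc$, so every bounded sequence of
real numbers has a limit.

\begin{prop}\label{small-degree}
Let $\gamma_n\in\Gamma$ and suppose that $d_n=d(\gamma_n)\to\infty$. There
is a connected algebraic subgroup $B\ne0$ of $G$, which is the same for $L$
and its powers, such that:
\begin{enumerate}
\item if $R_n$ is a relation for $\gamma_n$ of degree $o(d_n)$ and
$b_n\in B(\Qb)$, then $R_n$ is a relation for $\gamma_n+b_n$ for almost all
$n$;
\item the image of $\gamma_n$ in $(G/B)(F)$ has degree $o(d_n)$, in any
fixed projective embedding of $G/B$.
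\end{enumerate}
\end{prop}

This is Kolchin's theorem \cite{Kol} on points with a given logarithmic
derivative, applied over a field of functions of small degree. We include
the argument.

\begin{proof}
Let $\Omega=F^{\mathbf N}/\Uc$ be the ultrapower of $F$, with the
derivation $\partial=d/d\zeta$. Its field of constants
$\Lambda=\Qb^{\,\mathbf N}/\Uc$ is algebraically closed. Put
\[
 K=\{(f_n)\in\Omega\ \vert\ \deg f_n=o(d_n)\}.
\]
This is a subfield containing $\Lambda$, and it is stable under $\partial$
since $\deg\partial f\le2\deg f+c$. It is algebraically closed in $\Omega$,
since the degree of a root in $F$ of a monic polynomial over $F$ is at most
the sum of the degrees of the coefficients. Regard $\gamma=(\gamma_n)$ as a
point of $G(\Omega)$, and let $Y$ be the smallest closed subvariety of
$G_K$ that contains it. Then $Y$ is geometrically integral.

Let $\{\xi_i\}$ be a basis of the invariant vector fields on $G$, with dual
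basis $\{\omega_i\}$, and put $a_i=(\gamma_n^*\omega_i/d\zeta)\in\Omega$.
The pull-back of $\omega_i$ is additive in the section and $\Gamma$ is
finitely generated. So the functions $\gamma_n^*\omega_i/d\zeta$ lie in a
finite-dimensional $\Qb$-space, and $a_i\in K$. Let $\partial$ act on the
structure sheaf of $G_\Omega$ through the coefficients, and put
$\nabla=\partial+\sum_ia_i\xi_i$. This derivation is defined on $G_K$.
Since the $\xi_i$ are invariant, the chain rule gives
\[
 (\nabla\phi)(\gamma)=\partial(\phi(\gamma)),\qquad
 (\nabla\phi)(\,\cdot+\gamma)=\partial\bigl(\phi(\,\cdot+\gamma)\bigr)
\]
for a local function $\phi$. By the first identity the ideal of $Y$ is
stable under $\nabla$. By the second, the ideal of $W=Y_\Omega-\gamma$ is
stable under $\partial$.

It follows that $W$ is defined over $\Lambda$. Indeed, let $U\subset G$ be
an affine open set and take coordinates with respect to a $\Qb$-basis of
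$\Oc(U)$. A subspace of $\Oc(U)\otimes\Omega$ is spanned by its elements of
minimal support, which we may scale to have one coordinate equal to $1$. If
the subspace is stable under $\partial$, such an element is killed by
$\partial$, because its derivative has smaller support.

Let $w\in W(\Lambda)$. Then $Y-w$ is defined over $K$ and contains
$\gamma$, so $Y\subset Y-w$. As $W$ is irreducible this gives $W+w=W$.
Since also $0\in W$, the variety $W$ is a connected algebraic subgroup of
$G_\Lambda$. It is semiabelian, hence the closure of its torsion points,
and these belong to $G(\Qb)$. Thus $W$ comes from a subgroup $B$ of $G$,
and
\[
 Y_\Omega=\gamma+B_\Omega .
\]

(1): If $R_n$ has degree $k_n$, the coefficients of $R_n/t_0^{k_n}$ have
degree at most $ek_n$. They define a quadratic form over $K$ that vanishes
at $\gamma$. It therefore vanishes on $Y$, and in particular at
$\gamma+(b_n)$.

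(2): The image of $Y$ in $(G/B)_K$ has dimension $0$. So the image of
$\gamma$ is algebraic over $K$, hence rational over $K$, and its affine
coordinates have degree $o(d_n)$. Finally, (2) shows that $B\ne0$.
\end{proof}

\section{Bounded height}
\subsection{Hypersurfaces of small height through $\gamma(P)$}
\begin{thm}\label{key}
Let $\Gamma$ be admissible, and let $\gamma_n\in\Gamma$ and
$P_n\in C^\circ$ satisfy $d_n=d(\gamma_n)\to\infty$ and $h(P_n)\to\infty$.
Let $B$ be the subgroup in Proposition~\ref{small-degree}. If $f_n$ are
forms of a fixed degree in $\theta$ such that
\[
 f_n(\gamma_n(P_n))=0,\qquad h(f_n)=o\bigl(d_nh(P_n)\bigr),
\]
then $f_n$ vanishes on $\gamma_n(P_n)+B$ for almost all $n$.
\end{thm}
\begin{proof}
Replacing $L$ by a power, we may assume that the $f_n$ are linear. We drop
the index $n$, write $h=h(P)$ and $x=\gamma(P)$, and make all assertions
for almost all $n$. In particular $P\notin\Sigma$ and $h\ge1$.

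Assume that $f$ does not vanish on $x+B$, and let $Q$ be the series in
Proposition~\ref{osculate}. As $x+B$ is irreducible, there is
$b\in B(\Qb)$ such that
\begin{equation}\label{nonzero}
 Q_0(x+b)\ne0 .
\end{equation}

a) Apply Proposition~\ref{small-height} with
$\tau=\lceil d/\sqrt h\,\rceil$. Then $\tau=o(d)$, and
\begin{equation}\label{budget}
 e(k_1+\dots+k_r)\le 2d+o(d),\qquad h(R_i)\le cd\sqrt h=o(dh).
\end{equation}
Let $I$ be the set of indices $i$ for which $k_i/d\to0$. Substituting
$t=t(P_u)$ we regard $R_i$ as a vector in $\Qb[[u]]^{r+1}$. By
Lemma~\ref{size}(1) and \eqref{radii},
\begin{equation}\label{sizeR}
 \sigma(R_i)\le h(R_i)+k_i(eh+\log2)+\log(ek_i+1)\le ek_ih+o(dh).
\end{equation}

Let $y\in\Qb[[u]]^{r+1}$ be a coordinate vector of $\gamma(P_u)$ in the
embedding $\eta$, with $y(0)=\eta(x)$. The completed stalk of $\Mc$ at $P$
is the module $y^\perp$ of vectors orthogonal to $y$. It is a direct
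summand of rank $r$, and it contains $R_1,\dots,R_r$ and $Q$. Identify the
exterior product of $r$ vectors with the vector of their signed maximal
minors. Then $y$ generates $\bigwedge^ry^\perp$, so
\[
 R_1\wedge\dots\wedge R_r=\lambda y,\qquad\lambda\in\Qb[[u]] .
\]
The order of $\lambda$ is the order at $P$ of a non-zero global section of
the line bundle $\det\Mc\otimes\Hc^{k_1+\dots+k_r}$. This bundle has degree
$e\sum_i k_i-2d$. Hence
\begin{equation}\label{order}
 \ord\lambda=o(d).
\end{equation}

b) Write $Q=\sum_ia_iR_i$ with $a_i\in\Qb((u))$. We claim that
$\ord a_i\le0$ for some $i\notin I$. Otherwise
\[
 \sum_{i\in I}a_iR_i=Q-\sum_{i\notin I}a_iR_i
\]
is a power series with constant term $Q_0$. By
Proposition~\ref{small-degree}(1) it vanishes on the arc $\gamma(P_u)+b$,
and putting $u=0$ contradicts \eqref{nonzero}. We may take the same index
$i$ for almost all $n$.

c) Replace $R_i$ by $Q$ in the exterior product:
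\[
 R_1\wedge\dots\wedge Q\wedge\dots\wedge R_r=a_i\lambda y .
\]
This is a non-zero vector of power series, and its order $j$ is $o(d)$ by
b) and \eqref{order}. The coefficient of $u^j$ is a non-zero multiple of
$\eta(x)$. By Lemma~\ref{size}(1) and (2),
\[
 h(\eta(x))\le\sigma(Q)+\sum_{l\ne i}\sigma(R_l)+\log r!+j\ell .
\]
Here $\sigma(Q)=o(dh)$ by Proposition~\ref{osculate}(3), and $j\ell=o(dh)$
by \eqref{radii}. So \eqref{budget} and \eqref{sizeR} give
\[
 h(\eta(x))\le(2d-ek_i)h+o(dh).
\]
But $h(\eta(x))=2h(\theta(x))+O(1)=2dh+o(dh)$ by
Proposition~\ref{degrees}(3). Thus $k_i/d\to0$, which contradicts
$i\notin I$.
\end{proof}

The following consequence is uniform in the subvariety.

\begin{cor}\label{uniform}
Let $\Gamma$ be admissible and $l\ge1$. There is a constant $c$ with the
following property. Let $X\subset G$ be the common zero set of forms of
degree $l$ in $\theta$ of height at most $H$. If $\gamma\in\Gamma$,
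$d(\gamma)\ge c$, $P\in C^\circ$ and $\gamma(P)\in X$, then either $X$
contains a coset of positive dimension through $\gamma(P)$, or
\[
 h(P)\le c\Bigl(1+\frac{H}{d(\gamma)}\Bigr).
\]
\end{cor}
\begin{proof}
Otherwise there are counterexamples $(X_n,H_n,\gamma_n,P_n)$ with $c=n$.
Then $d_n\ge n$, $h(P_n)>n$ and $H_n<d_nh(P_n)/n$. Since $B\ne0$, one of
the forms defining $X_n$ does not vanish on $\gamma_n(P_n)+B$. This
contradicts Theorem~\ref{key}.
\end{proof}

\begin{remark}
For a linear equation in the $n$th powers of fixed functions, an inequality
of this shape is the main technical result of \cite{AMZ}, where the
coefficient of $H$ is explicit. The vanishing subsums excluded there
correspond to our cosets.
\end{remark}

\subsection{Families of subvarieties}
Let $Z\subset C\times G$ be a closed subset, with fibres $Z_P\subset G$. We
say that a section $\gamma$ \emph{lies in} $Z$ if $\gamma(P)\in Z_P$ for
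all but finitely many $P$. If it does not, then $\gamma(P)\in Z_P$ for only
finitely many $P$.

\begin{thm}\label{main}
Let $G$ be a semiabelian variety over $\Qb$, let $\Gamma\subset G(F)$ be a
finitely generated subgroup, and let $Z\subset C\times G$ be closed. Assume
one of the following:
\begin{enumerate}
\item $\Gamma$ is constant-free;
\item $G$ is an abelian variety, $\Gamma$ is cyclic, and $Z=C\times X$.
\end{enumerate}
Then the height is bounded on the set of points $P\in C^\circ$ such that
$\gamma(P)\in Z_P$ for some $\gamma\in\Gamma$ that does not lie in $Z$.
\end{thm}
\begin{proof}
We use induction on $\dim G$, the case $G=0$ being trivial. In case (2) the
set is empty if the generator of $\Gamma$ is constant, and otherwise no
non-zero multiple of the generator is constant. So in both cases we may
assume that $\Gamma$ is admissible.

Suppose that $\gamma_n(P_n)\in Z_{P_n}$, that $\gamma_n$ does not lie in
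$Z$, and that $h(P_n)\ge n$. Each section occurs only finitely often among
the $\gamma_n$, so $d_n=d(\gamma_n)\to\infty$ by
Proposition~\ref{degrees}(1). The set $Z$ is cut out by finitely many
bihomogeneous polynomials in $t$ and $\theta$. Hence $Z_{P_n}$ is cut out
by a fixed number of forms of fixed degrees, with heights at most
$c(1+h(P_n))=o(d_nh(P_n))$. By Theorem~\ref{key} there is a connected
subgroup $B\ne0$ such that
\[
 \gamma_n(P_n)+B\subset Z_{P_n}
\]
for almost all $n$.

Let $Z'\subset C\times G/B$ be the set of points whose whole inverse image
is contained in $Z$. It is closed, because $C\times G\to C\times G/B$ is an
open map. The image $\gamma_n'$ of $\gamma_n$ in $(G/B)(F)$ satisfies
$\gamma_n'(P_n)\in Z'_{P_n}$ for almost all $n$, and it does not lie in
$Z'$, since $\gamma_n$ does not lie in $Z$. Each of the assumptions (1) and
(2) is inherited by $G/B$, the image of $\Gamma$, and $Z'$. By induction
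$h(P_n)$ is bounded for almost all $n$, a contradiction.
\end{proof}

\begin{remark}
Some condition on constants is necessary; see the example
$(t^{n+1},2^nt^n)$ in the introduction of \cite{AMZ}. That $G$ is constant
was used to form the difference $\gamma(P_u)-\gamma(P)$. This has no
meaning in a non-isotrivial abelian scheme, and our proof does not extend
to that case.
\end{remark}

\section{Applications}
\subsection{Weierstrass points}
Assume that $g\ge2$. Let $\Lc$ be a line bundle on $C$ with
$N=h^0(\Lc)\ge1$, and let $\mathcal P^{N-1}(\Lc)$ be its bundle of
principal parts of order $N-1$. The Taylor map
\[
 H^0(\Lc)\otimes\Oc_C\to\mathcal P^{N-1}(\Lc)
\]
is a map between bundles of rank $N$, and in characteristic zero it is
injective (\cite{LT}, \cite[Prop.~3.1.1]{BK}). The finitely many points at
which it is not an isomorphism are the \emph{Weierstrass points} of $\Lc$.
They are the points $P$ with $H^0(\Lc(-NP))\ne0$.

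Let $J$ be the Jacobian of $C$, and $\hat h$ the N\'eron--Tate height of a
symmetric ample line bundle on $J$. Fix a divisor class $\xi$ of degree
one, and put
\[
 \iota(P)=P-\xi\in J,\qquad b(\Lc)=[\Lc]-(\deg\Lc)\xi\in J .
\]

\begin{thm}\label{weier}
There is a constant $c$ such that every Weierstrass point $P$ of a line
bundle $\Lc$ of degree at least $c$ satisfies
\[
 h(P)\le c\Bigl(1+\frac{\hat h(b(\Lc))}{(\deg\Lc)^2}\Bigr).
\]
\end{thm}
\begin{proof}
Let $\Theta\subset J$ be the divisor formed by the classes $D-(g-1)\xi$,
where $D$ is effective of degree $g-1$. If $\deg\Lc\ge2g-1$, then
$N=\deg\Lc-g+1$, and $P$ is a Weierstrass point if and only if
\[
 b(\Lc)-N\iota(P)\in\Theta .
\]
Take $G=J$ and $\Gamma=\mathbf Z\iota$, which is admissible. If the theorem
fails, there are counterexamples $(\Lc_n,P_n)$ with $c=n$. Put
$b_n=b(\Lc_n)$, $N_n=h^0(\Lc_n)$ and $\gamma_n=-N_n\iota$. Then
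$d_n=N_n^2d(\iota)\to\infty$, $h(P_n)\to\infty$ and
$\hat h(b_n)=o(d_nh(P_n))$.

The subgroup $B$ of Proposition~\ref{small-degree} equals $J$. For
otherwise the image of $\iota$ in $J/B$ is non-constant, as the differences
of points of $C$ generate $J$. The image of $\gamma_n$ then has degree
comparable to $N_n^2$, contrary to part (2) of that proposition.

Let $f$ be a form that vanishes on $\Theta$ but not on $J$, and put
$f_n=f(S_j(\theta,\theta(b_n)))$ for a fixed $j$. These forms have fixed
degree and height at most $c(1+\hat h(b_n))$. By Lemma~\ref{addition},
$f_n$ vanishes at $\gamma_n(P_n)$ but not on $J$. This contradicts
Theorem~\ref{key}.
\end{proof}

\begin{cor}\label{weier-cor}
Let $\Lc$ be an ample line bundle on a curve of genus at least two over a
number field. The Weierstrass points of all the powers $\Lc^n$, $n\ge1$,
form a set of bounded height. Consequently, for each $D$, only finitely
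many of them have degree at most $D$ over $\mathbf Q$.
\end{cor}
\begin{proof}
Since $J(\Qb)$ is divisible we can choose $\xi$ with
$(\deg\Lc)\xi=[\Lc]$. Then $b(\Lc^n)=0$, and Theorem~\ref{weier} applies to
all but finitely many $n$. The remaining powers have finitely many
Weierstrass points. The last assertion follows from Northcott's theorem.
\end{proof}

The classical higher order Weierstrass points are obtained when $\Lc$ is
the canonical bundle.

\begin{remark}
The dependence on $\Lc$ in Theorem~\ref{weier} is sharp up to the value of
$c$. Any point $P$ is a Weierstrass point of $\Lc=\Oc(aP)$ when
$a\ge2g-1$, and then $\hat h(b(\Lc))/a^2=\hat h(\iota(P))$, which by
\eqref{quasi} is comparable to $h(P)$ when $h(P)$ is large.
\end{remark}

\subsection{Groups of higher rank}
Let $A$ be an abelian variety, let $\iota:C\to J$ be as above, and let
$\Gamma$ consist of all the maps $\varphi\circ\iota$ with
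$\varphi\in\operatorname{Hom}(J,A)$. If such a map is constant modulo an
abelian subvariety $B$, then $\varphi(J)\subset B$, so it is zero modulo
$B$. Hence $\Gamma$ is constant-free, and Theorem~\ref{main} gives:

\begin{cor}
Let $Z\subset C\times A$ be closed. If $h(P)$ is sufficiently large, then
a homomorphism $\varphi:J\to A$ satisfies $\varphi(\iota(P))\in Z_P$ only
if $\varphi\circ\iota$ lies in $Z$.
\end{cor}

For $Z=C\times\{0\}$ this is the injectivity of specialisation on which the
theorem of Manin--Demjanenko rests.

We end with an equation that involves both a torus and an abelian variety.
Let $C$ be an elliptic curve with Weierstrass coordinate $x$, let
$G=\Gm\times C$, and let $\Gamma$ be generated by $(x,0)$ and
$(1,\mathrm{id})$. The connected algebraic subgroups of $G$ are $0$, $\Gm$,
$C$ and $G$, so $\Gamma$ is constant-free. Take for all fibres $Z_P$ the
closure in $G$ of the graph of $x$. Comparing poles, we see that
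$x\circ[n]=x^m$, with $n\neq0$, holds identically only if $|n|=m=1$. By
Theorem~\ref{main}, the solutions $P\in C(\Qb)$ of all the equations
\[
 x(nP)=x(P)^m,\qquad n\ne0,\quad(|n|,m)\ne(1,1),
\]
form a set of bounded height.

\begin{thebibliography}{99}
\bibitem{AMZ} F.~Amoroso, D.~Masser and U.~Zannier, \emph{Bounded height in
pencils of finitely generated subgroups}, Duke Math. J. 166 (2017),
2599--2642. We follow the numbering of arXiv:1509.04963.

\bibitem{BDK} F.~Barroero, G.~A. Dill and L.~K\"uhne, \emph{Intersecting a
curve in an abelian variety with multiples of another curve},
arXiv:2610.10212 (2026).

\bibitem{Beu} F.~Beukers, \emph{On a sequence of polynomials}, J. Pure
Appl. Algebra 117/118 (1997), 97--103.

\bibitem{BK} R.~B\"ogvad and R.~K\"allstr\"om, \emph{Geometric interplay
between function subspaces and their rings of differential operators},
arXiv preprint (2004).

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine
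Geometry}, Cambridge University Press, 2006.

\bibitem{BMZ} E.~Bombieri, D.~Masser and U.~Zannier, \emph{Intersecting a
curve with algebraic subgroups of multiplicative groups}, Internat. Math.
Res. Notices (1999), 1119--1140.

\bibitem{Bur} J.-F. Burnol, \emph{Weierstrass points on arithmetic
surfaces}, Invent. Math. 107 (1992), 421--432.

\bibitem{Dill} G.~A. Dill, \emph{Generalized Vojta--R\'emond inequality},
arXiv:1811.07784.

\bibitem{Hab} P.~Habegger, \emph{Intersecting subvarieties of abelian
varieties with algebraic subgroups of complementary dimension}, Invent.
Math. 176 (2009), 405--447.

\bibitem{HS} M.~Hindry and J.~H. Silverman, \emph{Diophantine Geometry: An
Introduction}, Springer, 2000.

\bibitem{Kol} E.~R. Kolchin, \emph{Algebraic groups and algebraic
dependence}, Amer. J. Math. 90 (1968), 1151--1164.

\bibitem{Kuh} L.~K\"uhne, \emph{The bounded height conjecture for
semiabelian varieties}, Compositio Math. 156 (2020), 1405--1456.

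\bibitem{LT} D.~Laksov and A.~Thorup, \emph{Weierstrass points on schemes},
J. Reine Angew. Math. 460 (1995), 127--164.

\bibitem{LR} H.~Lange and W.~Ruppert, \emph{Complete systems of addition
laws on abelian varieties}, Invent. Math. 79 (1985), 603--610.

\bibitem{Rem} G.~R\'emond, \emph{In\'egalit\'e de Vojta en dimension
sup\'erieure}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 29 (2000), 101--151.

\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil Theorem},
2nd ed., Vieweg, 1990.

\bibitem{Sil1} J.~H. Silverman, \emph{Heights and the specialization map
for families of abelian varieties}, J. Reine Angew. Math. 342 (1983),
197--211.

\bibitem{Sil2} J.~H. Silverman, \emph{Some arithmetic properties of
Weierstrass points: hyperelliptic curves}, Bol. Soc. Brasil. Mat. 21
(1990), 11--50.
\end{thebibliography}

\end{document}
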